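\documentclass[oneside,leqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathfrak{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\LT}{\mathrm{LT}}
\newcommand{\perf}{\mathrm{perf}}
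\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}

\title{Invertible spectra of finite type at every height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every height $n\geqslant 2$ and every prime $p>(3n)^7$, we determine the invertible $K(n)$-local spectra whose homotopy groups are finitely generated over $\Z_p$ in each degree. They are those for which the $p$-adic digits of the mod $p$ weight are eventually constant or eventually lie in $[n-1,p-n+1]$.
\end{abstract}

\maketitle

\section{Introduction}

A $K(n)$-local spectrum is \emph{of finite type} if each of its homotopy groups is a finitely generated $\Z_p$-module. Hovey and Strickland asked whether the $K(n)$-local sphere has this property, and a recent preprint \cite{OAI} gives a positive answer at all heights and primes. Other invertible spectra behave differently. For $n=2$ and $p\geqslant5$, almost none of them is of finite type \cite[Section 15]{HS}, and Li \cite{Li} found exactly which ones are. Li's proof rests on the complete height $2$ computation of Shimomura and Yabe \cite{SY}, which has no counterpart at larger heights.

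\begin{que}\label{question}
For an arbitrary height $n$, which invertible $K(n)$-local spectra are of finite type?
\end{que}

After suspending, we may work in the group $\Pic^0_{K(n)}$ of invertible spectra with even Morava module. The mod $p$ Morava module of such a spectrum is recorded by a homomorphism, recalled in Section \ref{sec:pic},
\[
e\colon \Pic^0_{K(n)}\longrightarrow \R=\lim_k\Z/p^k(p^n-1).
\]

\begin{defn}
Each $\alpha\in\R$ can be written uniquely as
\[
\alpha=a_0+(p^n-1)\sum_{i\geqslant1}a_ip^{i-1},\qquad 0\leqslant a_0<p^n-1,\quad 0\leqslant a_i<p\ \ (i\geqslant 1).
\]
We call $a_1,a_2,\dots$ the \emph{digits} of $\alpha$.
\end{defn}

\begin{thm*}[Theorem \ref{main}]
Let $n\geqslant2$ and $p>(3n)^7$. Let $X\in\Pic^0_{K(n)}$, and let $a_i$ be the digits of $e(X)$. Then $X$ is of finite type if and only if
\begin{enumerate}
\item the sequence $a_i$ is eventually constant, or
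\item $n-1\leqslant a_i\leqslant p-n+1$ for all large $i$.
\end{enumerate}
\end{thm*}

For $n=2$ this is Li's condition. For $n\geqslant3$ the range of permitted digits shrinks at both ends, although every constant sequence is still permitted. Most of the statement holds for much smaller primes.

\begin{thm*}[Theorem \ref{main}]
Let $p>\max(30n,(n^2+1)/2)$. The condition above is necessary. It is also sufficient, except possibly when $n-1$ and $p-n+1$ both occur infinitely often among the $a_i$.
\end{thm*}

\begin{rem}
We expect the criterion to hold without these bounds on $p$, but we do not prove this. The bounds are not optimized, and at height $2$ Li's theorem covers more primes than ours. We do not use \cite{OAI}.
\end{rem}

Following Barthel, Schlank, Stapleton and Weinstein \cite{BSSW1,BSSW2}, we pass from Lubin--Tate space to Drinfeld space and compare coherent and pro-\'etale cohomology up to bounded torsion. We keep the total error below one power of $p$, so that the comparison gives exact information modulo $p$. On the Drinfeld side the digits appear as the slopes of a piecewise linear function on the building. We then work one component of the semistable model at a time, in the spirit of \cite{GK}. For necessity, we multiply the classes of Miller, Ravenel and Wilson \cite{MRW} by classes coming from the infinitesimal symmetries of a perfect Igusa tower, of the kind used in \cite{CS}.

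Section \ref{sec:pic} recalls the Picard group. Section \ref{sec:red} reduces Question \ref{question} to group cohomology and moves it to Drinfeld space. Section \ref{sec:comp} contains the computation, and Section \ref{sec:ex} gives examples.

Throughout, $n\geqslant2$ and $p>\max(30n,(n^2+1)/2)$. We put $d=n-1$ and $Q=p^n-1$. Group cohomology is continuous, and \emph{acyclic} means that cohomology vanishes in all degrees, including zero.

\section{The Picard groups of $K(n)$-local categories at large primes}\label{sec:pic}

Let $G=\mathbb S_n$ be the Morava stabilizer group, a Poincar\'e duality group of dimension $n^2$. Let $A=(E_n)_0=W(\F)[[u_1,\dots,u_d]]$, with maximal ideal $\mm$. Enlarging the residue field is harmless, and we take $\F=\F_{p^{nd}}$. Let $H$ be the universal deformation and $\omega_H=(E_n)_2$ its module of invariant differentials.

The action of $G$ on a generator of $\omega_H$ is a cocycle with values in $\mu_Q\times(1+\mm)$. It can be raised to any power $\alpha\in\R$, which defines $\omega_H^\alpha$. We write
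\[
\omega^\alpha=\omega_H^\alpha/p .
\]
The element $v_h\in\omega^{p^h-1}$ is invariant modulo $I_h=(p,v_1,\dots,v_{h-1})$.

\begin{thm}[\cite{BSSW2}]
The group $\Pic^0_{K(n)}$ is isomorphic to $\R\oplus\Z_p$, with generators $S^2$ and $S[\det]^{\wedge(p-1)}$.
\end{thm}

Let $e$ be the projection to $\R$. Since $\det^{p-1}\equiv1$ modulo $p$, we have $(E_n)_0X/p\cong\omega^{-e(X)}$. For $n=2$ this is the invariant of \cite{Li}. Put
\[
\mathbf 1=\sum_{i\geqslant0}p^i\in\Z_p,\qquad \lambda=\frac{Q}{p-1}+Q\mathbf 1\in\R .
\]
Then $p\lambda=\lambda$, and $\omega^\lambda$ is the twist of $A/p$ by the mod $p$ reduced norm or its inverse. The digits of $\alpha$ are eventually constant exactly when $\alpha\in\Z+\Z\lambda$.

\section{Reduction modulo $p$}\label{sec:red}

We call $\alpha\in\R$ \emph{finite} if $H^*(G,\omega^{\alpha+t})$ is finite for every $t\in\Z$. In that case each $H^*(G,\omega^{\alpha+t}/I_h)$ is finite too, by induction on $h$.

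\begin{prop}\label{reduce}
A spectrum $X\in\Pic^0_{K(n)}$ is of finite type if and only if $\alpha=-1-e(X)$ is finite.
\end{prop}

\begin{proof}
The homotopy groups of $X$ are derived $p$-complete. So $X$ is of finite type if and only if each $\pi_k(X/p)$ is finite. After extending scalars to $\F$, the $E_2$-term of the descent spectral sequence for $X/p$ consists of the groups $H^s(G,\omega^{t-e(X)})$. They vanish for $s>n^2$. The action of $\F_p^\times\subset G$ shows that they also vanish unless $t\equiv e(X)$ modulo $p-1$. A nonzero differential would have length at least $2p-1>n^2$, so the spectral sequence collapses.
\end{proof}

From now on we write $\alpha=b_0+Q\sum b_ip^{i-1}$. For $\alpha=-1-e(X)$ we have $b_i=p-1-a_i$ for $i\geqslant1$.

\subsection*{The two towers}
Let $C=\mathbb C_p$, with $v(p)=1$. Fix rational powers of $p$ and an isomorphism $\Z_p(1)\cong\Z_p$. We neglect almost zero $\OO_C$-modules, which changes the exponents of $p$ below by arbitrarily small amounts.

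Let $\LT$ be the generic fibre of $\operatorname{Spf}A$ over $C$. Put $L_0=\Z_p^n$, $V=L_0[1/p]$ and $\Gamma=GL(L_0)$. We view $V$ as the space of rational linear forms on $\PP^d$. Drinfeld space $\Omega\subset\PP^d_C$ is the complement of the rational hyperplanes. We use two known facts.

\begin{enumerate}
\item[(A)] Trivializing $T_pH^\vee\cong L_0$ gives a perfectoid $\Gamma$-torsor $\LT_\infty\to\LT$. The Hodge--Tate map $L_0\otimes\hat\OO\to\omega_H\otimes\hat\OO$ defines a $G$-torsor $\LT_\infty\to\Omega$ \cite{Fa,SW}. So we have a single stack
\[
\cX=[\LT/G]=[\Omega/\Gamma],
\]
on which $\omega_H$ becomes $\OO(1)$ after inverting $p$. The mod $p$ reduced norm of $G$ corresponds to the mod $p$ character $\det^{\pm1}$ of $\Gamma$ \cite{St}.
\item[(B)] The cohomology of the complex
\[
0\to\Lie H^\vee\otimes\hat\OO^+\to L_0\otimes\hat\OO^+\to\omega_H\otimes\hat\OO^+\to0
\]
is killed by $p^{1/(p-1)}$ \cite{Fa}. Invert $p$, and identify the $i$th direct image of $\hat\OO$ on the \'etale site with $\Omega^i$, as in \cite{Sc}. Then the class of this extension is, up to sign, the Kodaira--Spencer isomorphism $\omega_H\otimes\omega_{H^\vee}\cong\Omega^1_A$ \cite{DR}.
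\end{enumerate}

Let $\cF_\alpha=\omega^\alpha\otimes_A\OO^+$, an invertible $\OO^+/p$-module on $\cX$. On a quasi-compact open substack it is isomorphic to $\cF_t$ for all integers $t$ close enough to $\alpha$.

A point $z$ of the cone over $\Omega$ gives a valuation $v_z(\ell)=v(\ell(z))$ on $V$. Valuations up to additive constants form the building of $V$, and the vertices are the $\Z$-valued ones. Let $\phi$ be a function on valuations that is affine on simplices and rational at vertices, with $\phi(y+c)=\phi(y)+tc$ for some $t\in\Z$. Let $\OO^+(\phi)\subset\OO(t)$ be the sheaf of homogeneous functions $f$ of degree $t$ with $v(f(z))\geqslant\phi(v_z)$. It is an invertible $\OO^+$-module on the \'etale site, locally generated by a monomial with rational exponents. Put
\[
\psi(y)=\int_{L_0}y(\ell)\,d\ell ,
\]
using the Haar measure of mass $1$. This function is affine on simplices and has values in $\frac1Q\Z[1/p]$ at vertices.

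\begin{lem}\label{metric}
On $\cX$ we have $\omega_H\otimes\hat\OO^+\cong\OO^+(\psi)\otimes\hat\OO^+$. Hence $\cF_t\cong\OO^+(t\psi)/p$ for $t\in\Z$.
\end{lem}

\begin{proof}
Dividing the image of $0\neq\ell\in L_0$ by a generator of $\omega_H$ gives a unit $f_\ell$ on $\LT_\infty$. Over a closed polydisc in $\LT$, the functions of finite level are dense. So some unit of finite level has the same absolute value as $f_\ell$ there. Its norm is a unit on the polydisc and has constant absolute value. Thus the average of $v(f_\ell)$ over a $\Gamma$-orbit is constant, and $\int_{L_0}v(f_\ell)\,d\ell$ is a rational constant $c$. It follows that $v(f_\ell)=v_z(\ell)-\psi(v_z)+c$. Now rescale by $p^c$.
\end{proof}

\subsection*{Detecting classes}
On $\PP^d_{\Z_p}$ consider the equivariant bundles
\[
W_r=\Sym^r(L_0^*)\otimes\OO(r)\quad(0\leqslant r\leqslant p-n),\qquad \cK=\Omega^d_{\PP^d}=\det L_0\otimes\OO(-n).
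\]
The tautological section $\sigma\in L_0^*\otimes\OO(1)$ gives inclusions $W_r\to W_{r+1}$. The trace on $H^0(W_r)=\operatorname{End}(\Sym^rL_0)$ sends $\sigma^r$ to a unit multiple of $\binom{r+d}{d}$, which is a unit. By equivariant Serre duality we get maps
\begin{equation}\label{eta}
\OO\xrightarrow{\ \sigma^r\ }W_r\longrightarrow\cK[d]
\end{equation}
whose composite $\eta$ generates $H^d(\PP^d,\cK)$. We pull these back to $(\cX,\OO^+)$.

\begin{prop}\label{detect}
Let $W$ be $W_r$ or $\cK[d]$. Every element in the kernel of
\[
H^s(G,\omega^\alpha)\otimes_\F\OO_C/p\longrightarrow H^s(\cX,\cF_\alpha\otimes W)
\]
is a multiple of $p^{3/4}$.
\end{prop}

\begin{proof}
By \eqref{eta} we may take $W=\cK[d]$. The Euler sequence pulls back to the Hodge--Tate sequence. So (B) identifies $\cK[1/p]$ with $(\Omega^d_A)^{-1}\otimes\hat\OO$, and
\[
p^{2d/(p-1)}\cK\subset(\Omega^d_A)^{-1}\otimes\hat\OO^+ .
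\]
Up to a unit, $\eta$ is the $d$th power of the class of the Euler sequence. Since $d<p$, it therefore corresponds to a unit multiple of the canonical generator of $(\Omega_A^d)^{-1}\otimes\Omega^d_A$.

Let $\mathbb D=\{v(u_i)\geqslant\epsilon\text{ for all }i\}\subset\LT$, for a small rational $\epsilon>0$. The $p$-power roots of the $1+u_i$ give an affinoid perfectoid $\Z_p^d$-cover of $\mathbb D$. So $H^i(\mathbb D,\hat\OO^+)=0$ for $i>d$. By the computation for a torus \cite[Section 5]{Sc}, the image of $H^d(\mathbb D,\hat\OO^+)$ in $\Omega^d(\mathbb D)$ consists of forms that are integral on the torus $v(u_i)=\epsilon$. It therefore lies in $p^{-d\epsilon}\Omega^d_A\otimes\OO^+(\mathbb D)$. Projecting to top cohomology gives a map in the derived category of smooth $G$-modules
\[
R\Gamma(\mathbb D,\cF_\alpha\otimes\cK)[d]\longrightarrow\omega^\alpha\otimes_A\OO^+(\mathbb D).
\]
Its composite with $\eta$ is the natural map from $\omega^\alpha$, multiplied by $p^{2d/(p-1)+d\epsilon}$ and a unit.

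A given element involves finitely many independent classes of $H^s(G,\omega^\alpha)$. They stay independent in $H^s(G,\omega^\alpha/\mm^N)$ for some $N$. Multiplying a power series by $p^{N\epsilon}$ and truncating it defines
\[
\omega^\alpha\otimes_A\OO^+(\mathbb D)\longrightarrow(\omega^\alpha/\mm^N)\otimes_\F\OO_C/p^{1-\epsilon}.
\]
This map is equivariant, because the constant terms of the $g(u_i)$ are divisible by $p$. If the element is in the kernel, its coefficients have valuation at least $1-2d/(p-1)-(N+d+1)\epsilon$. This exceeds $3/4$ for small $\epsilon$.
\end{proof}

\section{Computation of $H^*(G,\omega^\alpha)$}\label{sec:comp}

\subsection{Constant digits}

\begin{thm}\label{constant}
Every $\alpha\in\Z+\Z\lambda$ is finite.
\end{thm}

\begin{proof}
By Lemma \ref{metric} and (A), $\cF_\alpha=\OO^+(t\psi)/p\otimes\det^j$ for some integers $t,j$. The functions
\[
\psi_N(y)=\int_{L_0}\min\bigl(y(\ell),\,N+\min\nolimits_{L_0}y\bigr)\,d\ell
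\]
converge uniformly to $\psi$, since $\{\ell: y(\ell)>m+\min_{L_0}y\}$ has measure at most $p^{-m}$. Each $\psi_N$ is a finite average and makes sense on all of $\PP^d_C$. So $\OO^+(t\psi_N)/p\otimes\det^j$ extends to an equivariant invertible $\OO^+/p$-module $\cL$ on $\PP^d_C$. For large $N$, multiplication by $p^{1/4}$ on $\cF_\alpha$ factors through $\cL$.

If $H^s(G,\omega^\alpha)$ were infinite, Proposition \ref{detect} would make $(\OO_C/p^{1/2})^m$ a subquotient of $H^s(\cX,\cL)$ for every $m$. It is therefore enough to show that $H^s(\cX,\cL)$ is almost finitely generated.

We first treat compact supports, using the usual stratification (compare \cite{Or}). Filter $\PP^d_C$ by the closed unions of rational linear subspaces of dimension at most $r$. The graded pieces of $R\Gamma(\PP^d_C,\cL^{-1})$ are induced, from parabolic subgroups of $\Gamma$, from the compactly supported cohomology of Drinfeld spaces of dimension $r$. The cohomology of an $\OO^+/p$-vector bundle on a proper rigid space is almost finitely generated \cite{Sc,Za}. The cohomology of a compact $p$-adic Lie group preserves this property, by Lazard's resolutions \cite{La}. By Shapiro's lemma and induction on $r$, the groups $H^s(\Gamma,R\Gamma_c(\Omega,\cL^{-1}))$ are almost finitely generated.

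In Mann's formalism, the dualizing complex of a smooth morphism of dimension $d$ is $\OO^+/p(d)[2d]$ \cite[Section 1.2]{Ma}. Apply this to $\Omega$ over $C$, equivariantly for $\Gamma$, and use Poincar\'e duality for $\Gamma$. Then $R\Gamma(\cX,\cL)$ is a shift of the $\OO_C/p$-dual of the bounded complex $R\Gamma(\Gamma,R\Gamma_c(\Omega,\cL^{-1}))$. So its cohomology is almost finitely generated.
\end{proof}

\subsection{A vanishing theorem}
We fix an interval $I$, in one of three cases:
\[
\text{(I) } [n-1,p-n];\qquad \text{(II) } [n-2,p-n-1];\qquad \text{(III) } [n-2,p-n]\text{, with }p>(3n)^7.
\]

\begin{defn}
A digit is \emph{central} if it lies in $[p/8,7p/8]$. We call $\alpha$ \emph{admissible} if $b_i\in I$ for all $i\geqslant1$ and the $n$ base $p$ digits of $b_0$ are central.
\end{defn}

\begin{thm}\label{vanish}
If $\alpha$ is admissible and $b_i\neq\min I$ for infinitely many $i$, then $\omega^\alpha$ is $G$-acyclic.
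\end{thm}

For $k\in\Z$ let $\mu_k$ be $p-1$ times the fractional part of $\alpha/(Qp^k)$. For $k\geqslant1$, this fractional part has base $p$ expansion $0.b_k\dots b_1$ followed by the digits of $b_0$, repeated periodically. For $k\leqslant0$ only the digits of $b_0$ occur. So $\mu_k$ is a weighted average of these digits, and it is within $1$ of the leading one. For admissible $\alpha$ it lies in the interior of $I$.

Each vertex $x$ has the form $x(\sum c_iz_i)=\min(v(c_i)+x_i)$, for a basis $z_1,\dots,z_n$ of $L_0$ and integers $x_1\leqslant\dots\leqslant x_n$. These integers, up to a common shift, determine its $\Gamma$-orbit. Put
\[
\kappa(x)=\sum_i(x_n-x_i).
\]
Let $\tau x$ be the orbit obtained by lowering $x_n$ by $1$. We call a $\Gamma$-invariant rational function $\theta$ on vertices \emph{adapted} to $\alpha$ if, for all $y$,
\begin{equation}\label{adapted}
|\theta(y)-\theta(\tau y)|<1\quad\text{and}\quad \mu_{\kappa(y)-d}+\theta(y)-\theta(\tau y)\ \text{ lies in the interior of }I .
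\end{equation}
We extend such functions affinely over simplices.

Let $\hat\Omega$ be Deligne's semistable model of $\Omega$. It maps to $\PP^d_{\Z_p}$, so it carries $W_r$ and $\cK$. The components $D_x$ of its special fibre are indexed by vertices. The boundary of $D_x$ is the union of the divisors $D_x\cap D_y$, for $y$ adjacent to $x$. Given $\phi=t\psi+\theta$, we divide sections of $\OO(t)$ by $z_1^t$ and put
\[
\cM_x(\phi)=\OO_{D_x}\Bigl(-\sum_y\lceil\phi'(y)-\phi'(x)\rceil\,(D_x\cap D_y)\Bigr),\qquad \phi'(y)=\phi(y)-t\,y(z_1).
\]
This line bundle is equivariant for the stabilizer $\Gamma_x$, through its action on rational sections of $\OO(t)$. For a $\Gamma_x$-equivariant bundle $\mathcal G$ on $D_x$, write $\mathbb H(\mathcal G)=H^*(\Gamma_x,R\Gamma(D_x,\mathcal G))$.

\begin{prop}\label{vertex}
Let $\alpha$ be admissible, $\theta$ adapted, $x$ a vertex, and $t$ an integer with $t\equiv\alpha$ modulo $Qp^{\kappa(x)}$. Let $\cN=\cM_x(t\psi+\theta)\otimes\Omega^i_{D_x}(\log)$.
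In case \textup{(I)}, $\mathbb H(\cN)=0$. In case \textup{(II)}, $\mathbb H(\cN\otimes\cK)=0$. In case \textup{(III)}, the map
\[
\mathbb H(\cN\otimes W_r)\longrightarrow\mathbb H(\cN\otimes W_{r+2n^2})
\]
is zero whenever $r+2n^2\leqslant p/16$.
\end{prop}

\begin{proof}
We work over $\bar\F_p$. Let $L=\bigoplus\Z_pp^{-x_i}z_i$ and $\bar V=L/pL$, with the corresponding basis $\bar z_i$. Let $\bar V'=\langle\bar z_1,\dots,\bar z_d\rangle$, and let $h$ be the number of $i$ with $x_i<x_n$.

Let $S_1\subset\Gamma_x$ be the pro-$p$ group of elements that are upper unitriangular on $\bar V$. Let $\F_p^\times$ act by scaling $z_n$, and put $S=\F_p^\times\ltimes S_1$. The index of $S$ in $\Gamma_x$ is prime to $p$, so we may replace $\Gamma_x$ by $S$. \emph{Weights} refer to $\F_p^\times$ and lie in $\Z/(p-1)$, and $z_n$ has weight $1$. The subspaces
\[
Z_0=\langle z_1^*,\dots,z_h^*\rangle\ \subset\ Z=Z_0+\langle z_n^*\rangle\ \subset\ L_0^*/p
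\]
are $S$-stable.

\smallskip\noindent\emph{Step 1: slopes.}
For a subspace $U\subset\bar V$, let $x_U$ be the valuation obtained by raising $x$ by $1$ on the primitive vectors of $L$ that reduce into $U$. Let $U\subset\bar V'$, $U^+=U+\langle\bar z_n\rangle$ and $k=\kappa(x)-\dim U$. Moving $U$ to a coordinate subspace by $S_1$, we see that $\tau x_{U^+}=x_U$ and $\kappa(x_{U^+})=k+d$.

The two valuations differ, by $1$, exactly on the vectors $\ell'+cz_n$ with $\ell'\in\langle z_1,\dots,z_d\rangle$ and $x_U(\ell')>v(c)+x_n$. For $v(c)=j\geqslant0$, these $\ell'$ form a sublattice of $\Z_p^d$ of index $p^{k+d+jd}$. Hence
\[
\psi(x_{U^+})-\psi(x_U)=\sum_{j\geqslant0}\Bigl(1-\frac1p\Bigr)p^{-j}p^{-k-d-jd}=\frac{p-1}{Qp^k}.
\]
So the slope of $t\psi$ on this edge is congruent to $\mu_k$ modulo $p-1$, and it is multiplied by $p$ when $\dim U$ grows by $1$.

Let $\mu(U)$ be the slope of $\phi=t\psi+\theta$ on this edge. Let $\Sigma$ be the set of ceilings of all these slopes, of both $t\psi$ and $\phi$. By \eqref{adapted},
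\begin{equation}\label{Sigma}
\Sigma\subset[\min I+1,\max I]\pmod{p-1},
\end{equation}
and $\Sigma$ is covered by $n$ sets of three consecutive integers.

In Steps 2--4 we prove the following claim. Let $D'$ be the analogue of $D=D_x$ for $\bar V'$, with the projection $\pi\colon D\to D'$. Let $\mathcal E$ be an $S$-equivariant bundle on $D'$ of weight $\chi$. Let $0\leqslant r<p$, with $r=0$ if $h=0$. \emph{Then $\cN\otimes\pi^*\mathcal E\otimes\Sym^rZ$ is acyclic, provided that}
\begin{equation}\label{crit}
0\notin\chi+\Sigma+[0,d-1]-\bigl([0,d-1]\cup[r+1,r+d]\bigr)\pmod{p-1}.
\end{equation}

\smallskip\noindent\emph{Step 2: fibres.}
A point $b\in D'$ is a flag $0=U_0\subset\dots\subset U_s=\bar V'$, together with embeddings of the $U_j/U_{j-1}$ onto subgroups $T_j\subset\bar\F_p$, taken up to scalars. The map $\pi$ is log smooth, and $\pi^{-1}(b)$ is a tree of projective lines (see \cite{PS,Pu}). Up to the translations $\bar z_n\mapsto\bar z_n+\bar V'$, its components are $Y_1,\dots,Y_s$, where $Y_j$ belongs to the flag
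\begin{equation}\label{flag}
U_1\subset\dots\subset U_j\subset U_j^+\subset\dots\subset U_s^+ .
\end{equation}
The line $Y_j$ has a coordinate $w=\bar z_n/\ell$ of weight $1$, with $\ell\in U_j\setminus U_{j-1}$. Its nodes and marked points form the set $T_j\cup\{\infty\}$.

The derived $S$-invariants of the direct image of our bundle on $D'/S$ have coherent cohomology. By the theorem on formal functions, it is enough to prove acyclicity for the stabilizer $S_b$ on each fibre. Indeed, the quotients $\mm_b^a/\mm_b^{a+1}$ have weight $0$, so they are iterated extensions of trivial $S_b$-modules.

Near $Y_j$, remove the vertical part of the divisor of $\cM_x(\phi)$ by a pullback from $D'$. What remains imposes order at least $m(U_{j-1})$ along $T_j$ and degree at most $m(U_j)$ at $\infty$, where
\[
m(U)=\lceil\phi'(x_{U^+})-\phi'(x)\rceil-\lceil\phi'(x_U)-\phi'(x)\rceil\in\{\lceil\mu(U)\rceil-1,\ \lceil\mu(U)\rceil\}.
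\]
Assign the node between $Y_j$ and $Y_{j+1}$ to $Y_j$ if $m(U_j)=\lceil\mu(U_j)\rceil-1$, and to $Y_{j+1}$ otherwise. Require vanishing at the node on the other component. As the fibre is a tree, this gives an equivariant filtration of $\cM_x(\phi)$ on the fibre. Its pieces are induced from the following line bundles on the $Y_j$:
\[
\cL(c,c')=\{f:\operatorname{ord}f\geqslant c\text{ along }T_j,\ \deg f<c'\},\qquad c=\lceil\mu(U_{j-1})\rceil,\quad c'=\lceil\mu(U_j)\rceil .
\]
There is one exception. If $\mu(U_s)$ is an integer, then $c'=\mu(U_s)+1$ on $Y_s$. We add this number to $\Sigma$, which preserves the two properties in Step 1.

The bundle $\Omega_D^i(\log)$ is an extension of two pullbacks from $D'$, one of them twisted by the relative logarithmic differentials. That twist replaces $\cL(c,c')$ by $\cL(c-1,c'-1)\,dw$.

\smallskip\noindent\emph{Step 3: blocks.}
Fix $Y=Y_j$ and let $|T_j|=p^\rho$. The stabilizer $S_Y$ of $Y$ in $S_1$ acts on $Y$ through translation by $T_j$. For $a\leqslant a'$, let $M[a,a')$ be the subquotient of $\bar\F_p((w^{-1}))$ with basis $w^m$, $a\leqslant m<a'$. Since $\cL(c,cp^\rho)$ has degree $-1$, the complex $R\Gamma(Y,\cL(c,c'))$ is a shift of the subquotient with ends $cp^\rho$ and $c'$.

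Call $M[ap^l,a'p^l)$ a \emph{block} if $0\leqslant l<\rho$ and $pg\leqslant a<a'\leqslant pg+p$ for some integer $g$. Let $\mu$ be the slope of $t\psi$ for $U_{j-1}$, and put $c_l=\lceil p^l\mu\rceil\in\Sigma$. Then $p(c_l-1)<c_{l+1}\leqslant pc_l$, and $|c-c_0|$ and $|c'-c_\rho|$ are at most $1$. So any two consecutive terms of
\[
cp^\rho,\quad c_0p^\rho,\quad c_1p^{\rho-1},\quad\dots,\quad c_\rho,\quad c'
\]
are equal or are the ends of a block. Hence $R\Gamma(Y,\cL(c,c'))$ is built, by shifts and cones, from blocks with $a,a'\in\Sigma$ modulo $p-1$. The same holds for $\cL(c-1,c'-1)\,dw$ with $\Sigma-1$ in place of $\Sigma$, and $dw$ adds $1$ to all weights. It now suffices to show that, for a block $M$, the weights of $H^*(S_Y,M\otimes\Sym^rZ)$ lie in
\begin{equation}\label{weights}
\{a,a'\}+[0,d-1]-\bigl([0,d-1]\cup[r+1,r+d]\bigr).
\end{equation}

\smallskip\noindent\emph{Step 4: Lazard's spectral sequence.}
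Let $y$ be the barycentre of the simplex \eqref{flag}. The group $S_Y$ acts trivially on the graded pieces of that flag. So
\[
\omega_y(g)=\min_\ell\bigl(y((g-1)\ell)-y(\ell)\bigr)\geqslant\frac1{s+1}>\frac1{p-1}
\]
is a $p$-valuation on $S_Y$. For small $\epsilon>0$, $\omega_y-\epsilon$ is a $p$-valuation with abelian graded Lie algebra. By \cite[III.2.3]{La}, the graded ring of $\bar\F_p[[S_Y]]$ is then the symmetric algebra on a space $\mathfrak s$ of dimension $n^2$. Its weight decomposition is $\mathfrak s_{-1}\oplus\mathfrak s_0\oplus\mathfrak s_1$, with $\dim\mathfrak s_{\pm1}=d$. For a finite-dimensional filtered module, the Koszul cohomology of $\mathfrak s$ on the graded module converges to the cohomology of $S_Y$, compatibly with weights.

Filter $M$ by giving $w^m$ the degree $-(\frac1{s+1}-\epsilon)$ times the sum of the lowest $l+1$ base $p$ digits of $m$. An element that translates by $\xi\neq0$ has $\omega_y=1/(s+1)$, so this filtration is compatible with that of the group ring. Write $w_i=w^{p^i}$ and $\partial_i=\partial/\partial w_i$. By Lucas's theorem,
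\[
\gr M=\langle w_l^a,\dots,w_l^{a'-1}\rangle\otimes\bigotimes_{i<l}\langle1,w_i,\dots,w_i^{p-1}\rangle ,
\]
and such an element acts by $\sum_i\xi^{p^i}\partial_i$. Since $l<\rho$, the Moore determinant shows that $\mathfrak s_{-1}$ maps onto $\langle\partial_0,\dots,\partial_l\rangle$. Each $\partial_i$ has a single Jordan block on its factor. Its Koszul cohomology has weights $0,1$ for $i<l$, and $a,a'$ for $i=l$. The other $d-l-1$ generators act by zero. So $H^*(\mathfrak s_{-1},\gr M)$ has weights in $\{a,a'\}+[0,d-1]$. The space $\mathfrak s_1$ acts by zero on $\gr M$.

If $r=0$, this gives \eqref{weights}, since $\Lambda^*\mathfrak s_1^*$ has weights in $[-d,0]$. Let $r>0$. Filter $Z$ by the valuation dual to $y$, and raise the degree of $z_n^*$ by $\epsilon$. Then $\mathfrak s_{-1}$ acts by zero on $\gr Z$, because $Z_0$ is stable. If $\xi\in L_0^*$ kills $z_n$ and reduces into $Z_0$, the transvection $1+z_n\otimes\xi$ is trivial on $\bar V$, so it lies in $S_Y$. These elements show that $\mathfrak s_1$ maps onto $\Hom(\langle z_n^*\rangle,\gr Z_0)$.

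Thus, in suitable bases, $h$ generators of $\mathfrak s_1$ act on $\Sym^r\gr Z$ by $z_i^*\,\partial/\partial z_n^*$, and the other $d-h$ act by zero. In weight $-m$, the Koszul complex of the first $h$ has terms $\Sym^{r-m+i}Z_0\otimes\Lambda^i$ for $0\leqslant i\leqslant\min(h,m)$. As $r<p$, it is a truncated strand of the Koszul complex of a polynomial ring, up to nonzero scalars. It is exact unless $m<h$ or $m=r+h$. So $H^*(\mathfrak s_1,\Sym^r\gr Z)$ has weights in $-([0,d-1]\cup[r+1,r+d])$. Since $\mathfrak s_0$ has weight $0$, the K\"unneth formula gives \eqref{weights}. This proves the claim.

\smallskip\noindent\emph{Step 5: the case $h\geqslant1$.}
Here $\OO(1)|_D$ is pulled back from $D'$, and $\sigma$ is a nowhere vanishing section of $Z_0\otimes\OO(1)$. By \eqref{Sigma}, condition \eqref{crit} holds with $r=0$ and $\chi=0$ in case (I). It holds with $r=0$ and $\chi=1$, the weight of $\cK$, in case (II).

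In case (III) we have $\Sigma\subset[d,p-1-d]$. So for $\chi=0$, condition \eqref{crit} fails only when $r\in\Sigma+[-d,d-2]$. This excludes fewer than $2n^2$ residues. Let $r_0<r_1<\cdots$ be the nonnegative integers that are not excluded.

Let $F_aW_m\subset W_m$ be the $S$-stable subbundle of elements of degree at most $a$ in $z_{h+1}^*,\dots,z_d^*$. For $0\leqslant a\leqslant r$ put $m_a=a+r_{r-a}$. This sequence is non-increasing and lies in $[r,r+2n^2]$. Using the inclusions given by $\sigma$, we have
\[
W_r\ \subset\ W'=\sum_{a=0}^rF_aW_{m_a}\ \subset\ W_{r+2n^2}.
\]
The graded pieces of $W'$ are $\Sym^a\bigl((L_0^*/p)/Z\bigr)\otimes\Sym^{r_{r-a}}Z\otimes\OO(m_a)$. By the claim, $\cN\otimes W'$ is acyclic. So the map in question is zero.

\smallskip\noindent\emph{Step 6: the case $h=0$.}
Now $\kappa(x)=0$, so each element of $\Sigma$ is within $2$ of a central digit, modulo $p-1$. The bundle $\OO(1)|_D$ is a pullback from $D'$, twisted by the section $\infty\in Y_s$. Twisting by $\OO(m)$ changes $c'$ by $m$ on $Y_s$, which adds $|m|$ one-dimensional blocks in Step 3. Filter $\Sym^r(L_0^*/p)$ by characters, whose weights lie in $[-r,0]$, and use \eqref{weights} with trivial coefficients. All the resulting weights are within $r+n+1$ of a central digit for $W_r$, and within $2n$ for $\cK$. None of them is zero, by our bounds on $p$ and $r$. So $\cN\otimes W_r$ and $\cN\otimes\cK$ are acyclic.
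\end{proof}

In case (III), Proposition \ref{vertex} can be iterated only a limited number of times. We therefore begin with weights that have few non-central digits.

\begin{prop}\label{few}
If $\alpha$ is admissible and has at most $2n^2$ non-central digits, then $\omega^\alpha$ is acyclic.
\end{prop}

\begin{proof}
Put $q=64n^3$. If $k\geqslant1$ and $b_k$ is not central, let $\epsilon_k=2/q$ when $b_k<p/2$ and $\epsilon_k=-2/q$ otherwise. Put $\epsilon_k=0$ for all other $k$, and define
\[
\theta(y)=\sum_{j\geqslant0}\epsilon_{\kappa(\tau^jy)-d}.
\]
While the largest coordinate of $\tau^jy$ equals $m$, the function $\kappa$ runs through at most $n$ consecutive values, starting at $\sum_i\max(m-y_i,0)$. This starting value is strictly increasing for $m\geqslant y_1$, and $\kappa\leqslant d$ for $m\leqslant y_1$. So each value of $\kappa$ above $d$ occurs at most $n$ times. Hence $|\theta|\leqslant n\cdot2n^2\cdot2/q=1/16$.

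At a vertex, $\alpha\psi$ is well defined in $\mathbb Q/\Z$. Increase $\theta$ by less than $1/q$ at each vertex to get an invariant function $\theta_0$ with $\alpha\psi+\theta_0\in\frac1q\Z$. Then obtain
\[
\theta_0\leqslant\theta_1\leqslant\dots\leqslant\theta_{nq}=\theta_0+1
\]
by adding $1/q$ at the vertices of one type at a time, running cyclically through the $n$ types. We have $|\theta_j(y)-\theta_j(\tau y)-\epsilon_{\kappa(y)-d}|<2/q$, so every $\theta_j$ is adapted. Put $\mathcal G_j=\cF_\alpha\otimes\OO^+(\theta_j)$. Since $|\theta_0|<1/8$, multiplication by $p^{1/4}$ on $\cF_\alpha$ factors through $\mathcal G_0$.

Let $\nu$ be the specialization map to $\hat\Omega$, and let $\varpi=p^{1/(8n)}$. We compute $R^i\nu_*\mathcal G_j$ by the standard local method \cite{Sc,CK}. Near a given component, $\mathcal G_j=\OO^+(\phi_j)/p$, where $\phi_j=t\psi+\theta_j$ and $t$ is an integer close to $\alpha$. Take a small chart $T_0\cdots T_r=p$, with further invertible coordinates. Adjoin the $qp^m$th roots of all coordinates, for all $m$. This gives an affinoid perfectoid cover with group $\Z_p^d\times(\Z/q)^d$, on which $\OO^+(\phi_j)$ is generated by a monomial. In particular $R^i\nu_*\mathcal G_j=0$ for $i>d$.

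The sections on the cover decompose by characters. Nontrivial characters contribute cohomology killed by $p^{1/(p-1)}$, hence by $\varpi$. The trivial character gives
\[
\varpi R^i\nu_*\mathcal G_j\cong\nu_*\OO^+(\phi_j)\otimes\Omega^i_{\hat\Omega}(\log)\otimes\OO_C/(p/\varpi).
\]
Here the Kummer class of $T_a$ corresponds to $d\log T_a$. This identification is induced by the canonical one for $\hat\OO$, so it is independent of the chart and equivariant.

Filter $\varpi R^i\nu_*\mathcal G_0$ by the images of the $\varpi R^i\nu_*\mathcal G_j$. Since $\phi_j$ has values in $\frac1q\Z$, an inspection of monomials on the chart gives
\[
\nu_*\OO^+(\phi_j)/\nu_*\OO^+(\phi_{j+1})=\bigoplus_x\cM_x(\phi_j)\otimes\OO_C/p^{1/q}.
\]
The sum runs over the vertices of one type, and their components are disjoint. So $R\nu_*\mathcal G_0$ has a finite equivariant filtration with two kinds of pieces.
\begin{itemize}
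\item There are $n$ pieces killed by $\varpi$.
\item There are at most $n^2q$ other pieces. The cohomology of each is a product, over orbits of vertices, of groups $\mathbb H(\cN)\otimes\OO_C/p^{1/q}$ as in Proposition \ref{vertex}.
\end{itemize}
By the projection formula, this description is compatible with tensoring by $W_r$ or $\cK$.

In cases (I) and (II), it follows that $p^{1/2}$ kills $H^*(\cX,\cF_\alpha)$ and $H^*(\cX,\cF_\alpha\otimes\cK)$ respectively. In case (III), put $r=2n^2\cdot n^2q=128n^7<p/16$. Apply Proposition \ref{vertex} once for each piece of the second kind. We find that
\[
p^{1/2}\sigma^r\colon H^*(\cX,\cF_\alpha)\longrightarrow H^*(\cX,\cF_\alpha\otimes W_r)
\]
is zero. In all three cases, Proposition \ref{detect} gives $H^*(G,\omega^\alpha)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
Sums of two central digits cover $p$ consecutive integers. So a string of $2h$ central digits can represent any residue modulo $p^h-1$.

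Choose positions $k_1<\dots<k_n$ with $k_{h+1}\geqslant k_h+2n+1$. For $1\leqslant h\leqslant d$, suppose that adding $\Delta_h\neq0$ to $\alpha$ changes only the digits in positions $k_h,\dots,k_h+2h$. Suppose also that $\Delta_h$ is divisible by $Q(p^h-1)$. Then $N_h=|\Delta_h|/(p^h-1)$ is divisible by $p^{k_h-1}$ and is at most $p^{k_{h+1}-1}$. So
\[
J=(v_1^{N_1},\dots,v_d^{N_d})
\]
is generated by an invariant regular sequence in $A/p$, and $v_n^{p^{k_n-1}}$ is invariant modulo $J$.

For $T\subset\{1,\dots,d\}$ put $\alpha_T=\alpha+\sum_{h\in T}\Delta_h$. Let $\alpha_+$ be the one with $T=\{h:\Delta_h>0\}$. We obtain two facts.
\begin{enumerate}
\item[(a)] $\omega^{\alpha_+}/J$ is an iterated cone of the $2^d$ modules $\omega^{\alpha_T}$. If all but one of these $2^d+1$ modules are acyclic, so is the last.
\item[(b)] $\omega^{\alpha_+}/J$ does not depend on the digits in positions $\geqslant k_n$.
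\end{enumerate}

Suppose first that $\alpha$ has finitely many non-central digits, and induct on their number. By Proposition \ref{few} we may assume that there are more than $2n^2$. Let $k_1$ be the first non-central position, and let $k_{h+1}$ be the first one that is at least $k_h+2n+1$. At most $(2n+1)d<2n^2$ non-central digits lie below $k_n$. Choose $\Delta_h$ so that it makes the $2h$ digits starting at $k_h$ central.

If we make all digits in positions $\geqslant k_n$ central, Proposition \ref{few} applies to each of the resulting $2^d$ weights. So $\omega^{\alpha_+}/J$ is acyclic, by (a) and (b). The $\omega^{\alpha_T}$ with $T\neq\emptyset$ are acyclic by induction. By (a), so is $\omega^\alpha$.

In general, take $k_1$ arbitrarily large, and choose the $k_h$ with $b_{k_h+2h}>\min I$. Let $\Delta_h$ lower that digit by $1$ and make the $2h$ digits below it central. Then $\Delta_h<0$, so $\alpha_+=\alpha$. By (a), (b) and the first case, $\omega^\alpha/J$ is acyclic. These ideals $J$ tend to zero, so $\omega^\alpha$ is acyclic.
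\end{proof}

\begin{cor}\label{shift}
Suppose that $b_i\in I$ for all $i>i_0$, where $i_0\geqslant2n$, and that $b_i\neq\min I$ infinitely often.
\begin{enumerate}
\item Let $1\leqslant h\leqslant d$. Every class modulo $p^h-1$ contains an integer $t$ such that $\alpha+t$ has the same digits as $\alpha$ beyond $i_0$, and $\omega^{\alpha+t}/I_h$ is acyclic.
\item The weight $\alpha$ is finite.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Choose the new $b_1,\dots,b_{i_0}$ and the base $p$ digits of the new $b_0$ in $[p/5,4p/5]$. Sums of two such digits still cover $p$ consecutive integers. Let $g=\gcd(n,h)\leqslant n/2$, so that $\gcd(Q,p^h-1)=p^g-1$. We can prescribe $t$ modulo $p^g-1$ using $b_0$, and then modulo $p^h-1$ using $b_1,\dots,b_{2h}$. All the weights $\alpha+t-\sum_{i\in T}(p^i-1)$ with $T\subset\{1,\dots,h-1\}$ are then admissible. Now apply Theorem \ref{vanish}.

(2) We show that all $H^*(G,\omega^{\alpha+t}/I_h)$ are finite, by descending induction on $h$. This is clear for $h=n$. If it holds for $h+1$, multiplication by $v_h$ has finite kernel and cokernel on these groups. So finiteness depends only on $t$ modulo $p^h-1$, and (1) applies.
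\end{proof}

\subsection{Infinite families}
In this subsection $n\geqslant3$. Put $O=A/I_d=\F[[u]]$, $F=O[1/u]$ and $P=p^d-1$. Multiplication by $v_d$ identifies $O\otimes\omega^{\gamma-P}$ with $uO\otimes\omega^\gamma$. A \emph{representation} will mean a union of finite-dimensional continuous semilinear representations of $G$ over $F$.

\begin{thm}[{\cite[Section 5]{MRW}}]\label{mrw}
For each $i\geqslant1$, the module $O\otimes\omega^{Qp^i}$ has a generator $x_i$ that is invariant modulo $u^{a_{n,i}}$. Here $a_{n,1}=p$. For $i>1$, $a_{n,i}=pa_{n,i-1}+p-1$ if $i\equiv1$ modulo $d$, and $a_{n,i}=pa_{n,i-1}$ otherwise.
\end{thm}

The recursion shows that $a_{n,i}-Qp^{i-1}/P$ is periodic in $i$, hence bounded.

\begin{lem}\label{igusa}
There is an ind-\'etale $F$-algebra $B$, with commuting actions of $G$ and $\F_p^\times$, that has the following properties. Subscripts denote weights for $\F_p^\times$.
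\begin{enumerate}
\item $B_j^{1/p^r}$ is a union of finite iterated extensions of representations $F^{1/p^r}\otimes\omega^{j\lambda+t}$ with $t\in\Z$.
\item The ring $\F[[y_1,\dots,y_{n-2}]]$ acts on $B^{\perf}$ by $B$-linear $G$-maps, and each $y_i$ has weight $-1$.
\item For each $r$ there are $y_1^{(r)},\dots,y_{n-2}^{(r)}\in(y)^{p^r}$, of weight $-1$, whose Koszul complex on $B^{\perf}$ is a resolution of $B^{1/p^{dr}}$.
\end{enumerate}
Moreover, $\Omega^1_F\cong F\otimes\omega^{-\lambda+t}$ for some $t\in\Z$.
\end{lem}

\begin{proof}
Over $F$, the $p$-divisible group $H$ has a connected part of height $d$ and an \'etale quotient of height $1$. Let $B$ classify an isomorphism of the first with the Honda group $H_d$, together with a basis of the Tate module of the second. It is a torsor under $\mathbb S_d\times\Z_p^\times$, and $\F_p^\times$ acts through the second factor.

Take a $p$-typical coordinate on $H$. Let $\xi_r$ be the coordinate of a point of $H[p^r]$ that generates the \'etale quotient. The $\xi_r$ satisfy successive Eisenstein equations, so $F(\xi_r)$ is a field with uniformizer $\xi_r$. Its maximal separable subextension is generated by $\xi_r^{p^{dr}}$.

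The element $w=\xi_1^{p^d}$ has weight $1$, and $w^{p-1}$ is a uniformizer of $F$. The equivariant line $Ow$ has $(p-1)$st power $O\otimes\omega^{-P}$, and it has the same closed fibre as $\omega^{p^d}$. These two facts determine it, so
\[
Ow\cong O\otimes\omega^{\lambda-P/(p-1)}.
\]
The characters of $\mathbb S_d$ give integer powers of $\omega$. Filtering the regular representations of the finite quotients of $\mathbb S_d\times\Z_p^\times$ by characters now gives (1).

The group $H^{(p^d)}$ is defined over $F^p$, so we can pull back its invariant differentials along the point $w$ to $\Omega^1_{F(w)}$. This gives $F\otimes\omega^{p^d}\cong\Omega^1_F\otimes Fw$, which proves the last assertion.

By the description of $F(\xi_r)$, the algebra $B^{1/p^{dr}}$ is the $H_d[p^r]$-torsor of lifts of the chosen generator. So $B^{\perf}$ is a $T_pH_d$-torsor over $B$. By Cartier duality, the ring of functions on $H_d^\vee$ acts on it. This is a formal group of dimension $n-2$, and we choose coordinates $y_i$ on which $\F_p^\times$ acts linearly. After a faithfully flat base change the torsor is trivial, and the module is a sum of copies of the injective hull of $\F$. The elements $y_i^{(r)}=[p^r]^*y_i$ form a regular sequence, and their common kernel is $B^{1/p^{dr}}$. This proves (2) and (3).
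\end{proof}

To treat infinitely many classes at once, we use the following construction. A \emph{window} is a family of triples $(\gamma_i,l_i,l_i')$, with $\gamma_i\in\R$ and integers $l_i\leqslant l_i'$, indexed by an infinite set of positive integers $i$. Its \emph{ends} are $\gamma_i-Pl_i$ and $\gamma_i-Pl_i'$. For a finite-dimensional representation $M$ with a stable lattice $M^+$, put
\[
\cW(M)=\operatorname*{colim}_N\prod_iC^*\bigl(G,\ (u^{l_i-N}M^+/u^{l_i'-N}M^+)\otimes\omega^{\gamma_i}\bigr).
\]
This complex is independent of $M^+$ and exact in $M$. We extend $\cW$ to all representations by colimits. Below, $O(1)$ denotes a bounded sequence of integers.

\begin{lem}\label{window}
Suppose that the ends are $Q\beta_i+O(1)$ and $Q\beta_i'+O(1)$, where $\beta_i,\beta_i'\in\Z_p$ and $\beta_i-\beta_i'$ is an integer in $[0,p^i]$. Suppose that the coefficients of $p^0,\dots,p^{i+1}$ in $\beta_i+j\mathbf1$ and in $\beta_i'+j\mathbf1$ lie in $[n,p-n-1]$. Then $\cW(B_j^{\perf})$ is acyclic.
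\end{lem}

\begin{proof}
By Lemma \ref{igusa}(1), it suffices to treat $F^{1/p^r}\otimes\omega^{j\lambda+t}$. Absorb the twist into $\gamma_i$ and apply the $r$th power of Frobenius, replacing $i$ by $i+r$. This reduces us to $M=F$ and $j=0$, where the hypothesis may now fail for a bounded number of the lowest digits.

We have $l_i'-l_i\leqslant(p+1)p^i+O(1)$, and $v_n^{p^{i+2}}$ is invariant modulo $u^{p^{i+2}}$. So for large $i$ we may change the higher digits of both ends to central ones. Now fix $N$. At each end, raise one digit in a fixed large position by $1$, and apply Corollary \ref{shift}(1) in case (I) with $h=d$. This moves each end up to a weight $\gamma$ with $O\otimes\omega^\gamma$ acyclic. The shift is a multiple of $P$ between $PN$ and $PN'$, with $N'$ independent of $i$.

So, on the $i$th factor, the transition map from $N$ to $N'$ is zero or passes through an acyclic module. This holds for all large $i$. The finitely many remaining factors are killed by increasing $N'$.
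\end{proof}

\begin{prop}\label{infinite}
Suppose that infinitely many digits of $\alpha$ equal $p-1$ and infinitely many do not. Then for $0\leqslant a\leqslant n-2$, neither $\alpha+a\lambda$ nor $-\alpha-(a+1)\lambda$ is finite.
\end{prop}

\begin{proof}
Put $r=n+1$, and choose $\beta\in\Z_p$ with $p^{dr}Q\beta\in\alpha+\Z$. For infinitely many $i$, the coefficient of $p^{i-1}$ in $\beta$ is $p-1$ and that of $p^i$ is not. For these $i$,
\[
\beta=s_ip^i-\rho_i,\qquad s_i\in\Z_p^\times,\quad \rho_i\in\Z,\quad\rho_i\to\infty,\quad p^{i-1}-\rho_i\to\infty .
\]
Pass to a subsequence on which $s_i$ is constant modulo $p^2$ and $Q\rho_i\equiv t_0$ is constant modulo $P$. Put
\[
\alpha^\circ=Q\beta+t_0,\qquad\gamma_i=Qs_ip^i,\qquad m_i=(Q\rho_i-t_0)/P .
\]
Then $m_i\to\infty$, and $m_i\leqslant a_{n,i}$ for large $i$. By Theorem \ref{mrw},
\[
f_i=x_i^{s_i}/v_d^{m_i}\in H^0\bigl(G,(F/O)\otimes\omega^{\alpha^\circ}\bigr).
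\]

Choose $k_i\to\infty$ with $k_i<i$ and $l_i=\lceil Qp^{k_i}/P\rceil\leqslant m_i$. Put $l_i'=\lceil Qp^i/P\rceil$, and let $\cW$ belong to the window $(\gamma_i,l_i,l_i')$. Define a second exact functor by
\[
\mathcal Q(M)=\operatorname*{colim}_N\prod_iC^*\bigl(G,(M/u^{-N}M^+)\otimes\omega^{\alpha^\circ}\bigr).
\]
The connecting maps, followed by multiplication by $v_d^{m_i}$, give a natural map $\partial\colon\mathcal Q\to\cW[1]$ in the derived category. Let $f=(f_i)\in H^0\mathcal Q(F)$, and let $\xi\in H^1\cW(B^{\perf})$ be the image of $\partial f$.

\smallskip\noindent\emph{The class $\xi$ is nonzero.}
Suppose it is zero. Then there is a finite $G$-stable subalgebra $M\subset B_0^{\perf}$, with ring of integers $M^+$, in which the $x_i^{s_i}$ can be corrected by multiples of $u^{l_i-O(1)}$ so that they become invariant modulo $u^{l_i'-O(1)}$. For large $i$, the corrected elements still generate $M^+\otimes\omega^{\gamma_i}$. Raise them to a positive integer power $s'$ with $s's_i\equiv(p^2-1)/2$ modulo $p^2$. This gives a nonzero class in $H^0$ of $B_0^{\perf}$ for the window
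\[
\bigl(s'\gamma_i,\ -\lfloor l_i'/2\rfloor,\ \lfloor l_i'/2\rfloor\bigr).
\]
But Lemma \ref{window} applies to this window, with $j=0$, $\beta_i=s's_ip^i+(p^i-1)/2$ and $\beta_i'=\beta_i-p^i$. This is a contradiction.

\smallskip\noindent\emph{The $y_i$ act nilpotently.}
The ends of our original window correspond to $\beta_i=s_ip^i-p^{k_i}$ and $\beta_i'=(s_i-1)p^i$. Let $s^{(0)},s^{(1)}$ be the two lowest base $p$ digits of $s_i$. As $p>12n$, we can choose $j\in[2n,p-2n]$ such that $j+s^{(0)}$ and $j+s^{(1)}$ also lie in $[2n,p-2n]$ modulo $p$. By Lemma \ref{window}, $H^*\cW(B^{\perf})$ vanishes in weight $j$. Each $y_i$ lowers weights by $1$, so $(y)^{p-1}$ kills $H^*\cW(B^{\perf})$.

Let $\mathrm{Kos}$ be the Koszul complex of Lemma \ref{igusa}(3), with exterior generators $e_1,\dots,e_{n-2}$ of weight $1$. If we apply $\cW$ to the Koszul complex on any subset of the $y_i^{(r)}$, the cohomology is killed by $(y)^{2^n(p-1)}$. Since $p^r\geqslant2^n(p-1)$, every $y_i^{(r)}$ acts on it by zero. So the long exact sequences for adjoining one variable at a time break into short exact sequences. Hence $\xi e_1\cdots e_{n-2}\neq0$, and therefore
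\begin{equation}\label{nonzero}
\xi\,e_1\cdots e_a\neq0\quad\text{in }H^{a+1}\cW(\mathrm{Kos}_a).
\end{equation}

\smallskip\noindent\emph{Conclusion.}
The class \eqref{nonzero} is $\partial(fe_1\cdots e_a)$, and $\mathrm{Kos}_a$ is a resolution of $B_a^{1/p^{dr}}$. So $\partial$ is nonzero on cohomology for some finite iterated extension $M$ of representations $F^{1/p^{dr}}\otimes\omega^{a\lambda+t}$. Consider the connecting map
\[
H^*\bigl(G,(M/M^+)\otimes\omega^{\alpha^\circ}\bigr)\longrightarrow H^{*+1}\bigl(G,M^+\otimes\omega^{\alpha^\circ}\bigr).
\]
Each class in its image dies after enlarging the lattice. If the image were finite, one enlargement would kill all of it, and $\partial$ would be zero. So both groups are infinite.

By Frobenius, $M\otimes\omega^{\alpha^\circ}$ is an iterated extension of $G$-modules $F\otimes\omega^{\alpha+a\lambda+t}$. The second group is infinite, so $\alpha+a\lambda$ is not finite. By the residue pairing and Poincar\'e duality for $G$, the cohomology of $(F/O)\otimes\omega^\gamma$ is dual to that of $\Omega^1_O\otimes\omega^{-\gamma}$. The first group is infinite, so the formula for $\Omega^1_F$ in Lemma \ref{igusa} shows that $-\alpha-(a+1)\lambda$ is not finite.
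\end{proof}

\subsection{The classification}
We can now answer Question \ref{question}.

\begin{thm}\label{main}
Let $n\geqslant2$ and $p>\max(30n,(n^2+1)/2)$. Let $X\in\Pic^0_{K(n)}$, and let $a_i$ be the digits of $e(X)$.
\begin{enumerate}
\item If $X$ is of finite type, then the $a_i$ are eventually constant or eventually lie in $[n-1,p-n+1]$.
\item If the $a_i$ are eventually constant, or eventually lie in $[n-1,p-n]$, or eventually lie in $[n,p-n+1]$, then $X$ is of finite type.
\item If $p>(3n)^7$, the converse of \textup{(1)} holds.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\alpha=-1-e(X)$, with digits $b_i=p-1-a_i$. Parts (2) and (3) follow from Proposition \ref{reduce}, Theorem \ref{constant} and Corollary \ref{shift}(2).

For $n=2$, part (1) is contained in \cite{Li}. Let $n\geqslant3$, and suppose that $\alpha$ is finite and not in $\Z+\Z\lambda$. By Proposition \ref{infinite}, the digits of $\alpha-a\lambda$ and of $-\alpha-\lambda-a\lambda$ are eventually at most $p-2$, for each $0\leqslant a\leqslant n-2$. Adding $\lambda$ to such an element raises all but finitely many of its digits by exactly $1$. Starting from $a=n-2$, we find that the digits of $\alpha$ and of $-\alpha-\lambda$ are eventually at least $n-2$. The digits of $-\alpha-\lambda$ are eventually $p-2-b_i$. So $n-2\leqslant b_i\leqslant p-n$ for all large $i$.
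\end{proof}

\section{Examples}\label{sec:ex}

Let $p>(3n)^7$.

\begin{enumerate}
\item Every power of $S[\det]$ has weight in $\Z\lambda$, so it is of finite type.

\item Suppose that the digits of $e(X)$ alternate between $1$ and $2$. Then $X$ is of finite type if $n=2$, but not if $n\geqslant3$.

\item The torsion subgroup of $\Pic^0_{K(n)}$ is cyclic of order $p^n-1$. For a torsion element, the sequence $a_1,a_2,\dots$ repeats the $n$ base $p$ digits of $a_0$. Counting the permitted strings, we see that exactly
\[
(p-2n+3)^n+2n-4
\]
torsion elements are of finite type.

\item The weights $e(X)$ of the spectra of finite type form an uncountable dense subset of $\R$. It has Haar measure zero and Hausdorff dimension $\log(p-2n+3)/\log p$. This extends \cite[Theorem 15.1]{HS} to all heights, for these primes.

\item The Gross--Hopkins dual of $X$ is $X^{-1}\wedge\Sigma^{n^2-n}S[\det]$, and its weight lies in $\lambda-e(X)+\Z$ \cite{HG}. This operation preserves $\Z+\Z\lambda$. On the other weights of finite type, it eventually replaces $a_i$ by $p-a_i$, which preserves $[n-1,p-n+1]$. So $X$ is of finite type if and only if its Gross--Hopkins dual is, as Li showed at height $2$.
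\end{enumerate}

\end{document}
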